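\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\phi{\varphi}
\def\dt{\partial_t}
\def\Lie{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Singularities of Ricci Flow from Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that negative sectional curvature does not imply long time existence for Ricci flow on closed manifolds. In each dimension $n\ge4$, every closed hyperbolic manifold has a finite cover carrying an open set of metrics with negative curvature operator whose Ricci flows become singular in finite time. These metrics contain a large region close to $\H^2\times S^{n-2}$. We follow its evolution with a weighted $L^2$ Lyapunov function until a thin neck has formed.
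\end{abstract}

\maketitle

\section{Introduction}
We consider the lifespan of Ricci flow
\begin{equation}\label{eq:RF}
\begin{cases}
\dt g=-2\Ric(g)&\text{on }M\times(0,T),\\
g(0)=g_0&\text{on }M,
\end{cases}
\end{equation}
where $M^n$ is closed and $g_0$ has negative sectional curvature.

\begin{definition}
The flow \eqref{eq:RF} is \emph{immortal} if its maximal existence time $T$ is infinite. Otherwise it \emph{becomes singular in finite time}.
\end{definition}

In the second case the curvature is unbounded as $t\to T$, see \cite{Ham82}. A negatively curved metric initially expands in every direction, and a hyperbolic metric does so forever. This raises the question whether negative sectional curvature always makes the flow immortal. As far as we know, it has been open in every dimension $n\ge3$. We give a negative answer for all $n\ge4$.

\begin{theorem}\label{thm:main}
Let $n\ge4$ and let $M_0$ be a closed hyperbolic $n$-manifold. Then there are a finite cover $M$ of $M_0$ and a smooth metric $g_0$ on $M$ with the following properties.
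\begin{enumerate}[(i)]
\item The curvature operator of $g_0$ is negative definite. In particular, all sectional curvatures are negative.
\item The metric $g_0$ agrees with the hyperbolic metric outside a tube around one closed geodesic, and is joined to the hyperbolic metric by a path of metrics with negative curvature operator.
\item The Ricci flow starting at $g_0$, or at any metric in some $C^\infty$-neighbourhood of $g_0$, becomes singular in finite time.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $n\ge4$. There is a Ricci flow on a closed $n$-manifold which starts with negative curvature operator and whose largest sectional curvature is unbounded above on a finite time interval. There is also a complete metric on $\R^n$, with sectional curvatures between two negative constants, which has no immortal complete Ricci flow with curvature bounded on compact time intervals.
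\end{corollary}

\begin{remark}
Our construction needs spheres of dimension $n-2\ge2$, so it does not apply to $n=3$. It also says nothing about metrics with sectional curvatures arbitrarily close to $-1$. We do not determine the blow-up limit at the singular time.
\end{remark}

Negatively curved metrics have immortal flows on surfaces, by R. Hamilton \cite{Ham88}, and if they are K\"ahler, see \cite{Cao,TZ}. Long time existence and convergence near hyperbolic metrics were established under various closeness assumptions by R. Ye \cite{Ye}, H. Li and H. Yin \cite{LY}, O. Schn\"urer, F. Schulze and M. Simon \cite{SSS}, R. Bamler \cite{BamCusp,BamSym}, and R. Jiang and F. Vargas Pallete \cite{JVP}.

The closest earlier result in the opposite direction is due to F. T. Farrell and P. Ontaneda \cite{FO}. In dimensions above ten, they showed that the normalised flow of an arbitrarily pinched negatively curved metric need not converge to a negatively curved Einstein metric. Their topological argument does not decide whether the flow is immortal. The neckpinches of M. Simon \cite{Simon00} and of S. Angenent and D. Knopf \cite{AK} start from necks which are already positively curved. In our examples the flow has to create both the positive curvature and the neck.

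The analytic method comes from \cite{SSS}. There the $L^2$-norm of a perturbation is shown to be a Lyapunov function for Ricci--DeTurck flow, because a bound for the bottom of the spectrum of hyperbolic space \cite{McKean} lets the gradient term absorb the reaction term. Interior estimates then turn integral bounds into pointwise ones. We localise this argument and apply it to a background which itself becomes singular. Exponentially weighted $L^2$-estimates were used for Einstein metrics in \cite{HJ}, and changing a hyperbolic metric inside a wide tube goes back to \cite{GT,FJ}.

We now describe the proof and the organisation of the paper.

In Section \ref{sec:initial} we construct metrics $g_H+b^2\sigma$, with base in the hyperbolic plane and fibre $S^{n-2}$. Negative curvature forces $b$ to be convex with $|\nabla b|>1$, so there is no neck. We choose $b$ close to a large constant $B$ on a large disc. During a time of order $B^2$, the flow stretches the base by a factor of order $B$. This removes the slope of $b$, and the spheres shrink. Meanwhile $b^2$ nearly solves a heat equation on the base. In two dimensions, the heat equation can create a local minimum from a convex function without critical points. We arrange for it to create one of relative depth $B^{-1/2}$.

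Section \ref{sec:close} contains the Lyapunov estimate. Our errors have size about $B^{-1}$, so they must grow by a factor smaller than $B^{1/2}$. The maximum principle only gives the factor $B^2$. The $L^2$-method gives less than $B^{1/3}$.

In Section \ref{sec:follow} we transfer this estimate to the Ricci flow on $M$, about which we assume nothing outside the region considered. In Section \ref{sec:sing} we show by a winding number argument that the local minimum forces a singularity. Appendix \ref{app} records the standard estimates that we use.

\section{Initial Metrics}\label{sec:initial}
Set $k:=n-2$ and $\kappa:=2(k-1)$. Let $\sigma$ be the unit round metric on $S^k$ and let $g_H$ be the metric of curvature $-1$ on $\H^2$. Everything depends on a parameter $B$, which is always assumed to be sufficiently large. We put
\[\Lambda:=\log B,\qquad \rho:=10\Lambda,\qquad L:=100\Lambda,\qquad R:=\Lambda^3.\]
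Constants $C$, $C_j$ are independent of $B$ and $M$, and $c(n)$ depends only on $n$. We write $P\lesssim P'$ if $P\le C\Lambda^CP'$, and $o(1)$ refers to $B\to\infty$. Geodesic discs in $\H^2$ are denoted by $D_r(p)$.

Write $M_0=\H^n/\Gamma$ and fix a primitive element $\gamma\in\Gamma$. Let $A\subset\H^2$ be a geodesic and let $d$ be the signed distance from $A$. In polar coordinates around the axis of $\gamma$, the space $\H^n$ is $\{d\ge0\}\times S^k$, with the spheres over $A$ collapsed, and its metric is $g_H+\sinh^2d\,\sigma$. The element $\gamma$ acts by an orthogonal map on $S^k$ and by a translation along $A$, which we also call $\gamma$.

\begin{lemma}\label{lem:neg}
Let $b$ be a smooth $\gamma$-invariant function on $\{d\ge0\}$ with $b=\sinh d$ near $A$. Assume that $\nabla^2b>0$ and $b>d$ on $\{d>0\}$. Then $g_H+b^2\sigma$ is a smooth $\gamma$-invariant metric with negative curvature operator.
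\end{lemma}
\begin{proof}
The metric is hyperbolic near the axis. Elsewhere, by the formulas for warped products \cite{BO}, the curvature operator is block diagonal. It equals $-1$ on $\Lambda^2T\H^2$, $-b^{-1}\nabla^2b\otimes\id$ on $T\H^2\otimes TS^k$, and $b^{-2}(1-|\nabla b|^2)$ on $\Lambda^2TS^k$. Convexity along the geodesics orthogonal to $A$ gives $|\nabla b|\ge b/d>1$.
\end{proof}

Fix a smooth function $f$ on $[0,\infty)$ with $f=\sinh$ on $[0,\frac12]$, $f''>0$ on $(0,\infty)$ and $f'\le2$, all of whose derivatives are bounded. Fix also a smooth convex function $F$ on $\R$ with $F=0$ on $(-\infty,0]$, $F>0$ on $(0,\infty)$ and $F'=1$ on $[1,\infty)$.

Define $\ell$ by $f(\ell+\rho+1)=B$, so that $\ell\ge B/3$. Choose upper half-plane coordinates $z=x+iy$ in which $A=\{|z|=e^\ell\}$ and
\[\sinh d=\frac{e^{2\ell}-|z|^2}{2e^\ell y}.\]
Then $d=\ell-\log y+o(1)$ for $|z|\le3$. Put
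\[o:=ie^{-\rho-1},\qquad D_r:=D_r(o),\qquad Q:=\{|x|\le2,\ e^{-2\rho-4}\le y\le1\}.\]
We have $f(d(o))=B$ and $D_2\subset Q\subset D_{4\rho}$.

Choose $\ell_0\ge1$, depending only on $\gamma$, so large that the half-plane $\{|z|<Y\}$, $Y:=e^{\ell-\ell_0}$, is disjoint from its translates under the nontrivial powers of $\gamma$. This half-plane has distance $\ell_0$ from $A$ and contains $D_{R+2}$. It also contains the half-planes over the intervals $[1,Y]$ and $[-Y,-1]$. The signed distances $s_\pm$ from their boundaries are given by
\[\sinh s_\pm=\frac{(\pm x-1)(Y\mp x)-y^2}{(Y-1)y}.\]
We define
\begin{equation}\label{eq:psi}
\psi:=F(d-\ell-2\rho-2)+\sum_{j\in\Z}\big(F(s_+)+F(s_-)\big)\circ\gamma^j .
\end{equation}
Let $\psi_\tau:=e^{\tau\Delta}\psi$ be its evolution under the heat equation on $\H^2$. The zero set of $\psi$ contains a large disc around $o$ and a thin corridor leading to $A$. The heat equation fills in the corridor long before it affects $o$.

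\begin{lemma}\label{lem:psi}
The function $\psi$ is nonnegative, convex and $\gamma$-invariant. It vanishes on $\{d\le1\}\cup D_\rho$, and $|\nabla^j\psi|\le C_j$ for $j\ge1$. There is an absolute constant $c_0>0$ such that for $0\le\tau\le\Lambda+1$:
\begin{enumerate}[(a)]
\item $|\nabla^j\psi_\tau|\lesssim1$ on $D_{R+1}$ for each $j\ge0$;
\item $0\le\psi_\tau\le B^{-1}$ on $D_1$;
\item $\psi_\tau\ge c_0$ on $\partial Q$, provided that $\tau\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $s$ is the signed distance from a geodesic, then $\nabla^2s=\tanh s\,(g_H-ds^2)$. So each term in \eqref{eq:psi} is convex with bounded derivatives, and at most two terms are nonzero at any point. All terms vanish on $\{d\le1\}$. On $D_\rho$ we have $|x|<1$ and $e^{-2\rho-1}\le y<1$, so they vanish there too.

Let $r:=\dist(o,\cdot)$. We have $\psi\le C\sqrt{1+r^2}$ and $\Delta\sqrt{1+r^2}\le3$. Hence $\psi_\tau\le C(1+r+\tau)$, and (a) follows from interior estimates for the heat equation. We also have $\psi\le C\rho e^{-\rho}\cosh r$ and $\Delta\cosh r=2\cosh r$. Hence $\psi_\tau\le C\rho e^{2\tau-\rho}\cosh r$, which gives (b).

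On the bottom side of $Q$ we have $\psi\ge F(1)$. On the vertical sides, one of $\sinh s_\pm$ is at least $\frac12$. Each point of the top side is within distance $4$ of a vertical side. So every point of $\partial Q$ is within distance $4$ of a point where $\psi$ exceeds a positive absolute constant. As $\psi$ is uniformly Lipschitz and the heat kernel is positive, $\psi_1\ge c_0$ on $\partial Q$. Finally $\Delta\psi\ge0$, so $\psi_\tau$ is nondecreasing in $\tau$.
\end{proof}

\begin{proposition}\label{prop:initial}
There are a finite cover $M$ of $M_0$ and a metric $g_0$ on $M$ which satisfies (i) and (ii) of Theorem \ref{thm:main} and contains an embedded copy of $D_{R+1}\times S^k$. On this copy, the metric $h(0):=g_H+(B^2+2B^{3/2}\psi)\sigma$ and its connection satisfy
\begin{equation}\label{eq:initial}
|\nabla^j(g_0-h(0))|\lesssim B^{-1}\qquad\text{for each }j\ge0.
\end{equation}
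\end{proposition}
\begin{proof}
The function $b_1:=f(d)+B^{1/2}\psi$ satisfies the assumptions of Lemma \ref{lem:neg} and grows at most linearly in $d$. On $D_{R+2}$ we have $|f(d)-B|\lesssim1$. Thus $b_1^2-B^2-2B^{3/2}\psi$ and its derivatives are $\lesssim B$ there. This gives \eqref{eq:initial} for $g_H+b_1^2\sigma$.

We now modify $b_1$ far from the axis. Let $d_1:=d(o)+R+2$. Let $\chi$ be a smooth cut-off function with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and put
\[\beta(d):=\sinh d-(\sinh d_1+2)\chi(d-d_2).\]
For large $d_2>d_1$, we have $\beta',\beta''>0$ on $(0,\infty)$, $\beta<b_1-1$ on $\{d\le d_1\}$, and $\beta>b_1+1$ on $\{d\ge d_2\}$. Let $b$ be a regularised maximum of $b_1$ and $\beta$ which equals the maximum where they differ by at least $1$. Then $b\ge b_1$ satisfies the assumptions of Lemma \ref{lem:neg}. It equals $b_1$ on $D_{R+2}$ and $\sinh d$ on $\{d\ge d_2+1\}$. Convex combinations of $b$ and $\sinh d$ also satisfy these assumptions, which gives the path in (ii).

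It remains to embed the tube of radius $d_2+2$. The stabiliser of the axis in $\Gamma$ is $\langle\gamma\rangle$. Only finitely many other double cosets $\langle\gamma\rangle\alpha_i\langle\gamma\rangle$ move the axis to within distance $2d_2+4$ of itself, and $[\gamma,\alpha_i]\ne1$ for each $i$. As $\Gamma$ is residually finite, there is a homomorphism $\pi$ to a finite group with $\pi([\gamma,\alpha_i])\ne1$ for all $i$. The subgroup $\Gamma':=\pi^{-1}\langle\pi(\gamma)\rangle$ contains $\gamma$ and meets none of these double cosets. So the tube embeds in $M:=\H^n/\Gamma'$, and we let $g_0$ be $g_H+b^2\sigma$ on it.
\end{proof}

\section{Closeness}\label{sec:close}
Let $\theta\in(0,1)$ be a constant, to be chosen in Section \ref{sec:sing} in terms of $n$ and $c_0$. On $D_{R+1}\times S^k$ we define
\[h(t):=a\,g_H+v\,\sigma,\qquad a:=1+2t,\qquad v:=\bar v+2B^{3/2}\psi_{\frac12\log a},\qquad\bar v:=B^2-\kappa t.\]
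Thus $v\ge\bar v$ and $\dt v=a^{-1}\Delta_{g_H}v-\kappa$. Let $t_1<t_2$ be determined by
\[\bar v(t_1)=\tfrac12B^2,\qquad\bar v(t_2)=\theta B^{3/2}.\]
We only consider $0\le t\le t_2$. Norms and covariant derivatives refer to $h(t)$ unless indicated otherwise. The relevant length scale is
\[\lambda(t):=\min\{a,\bar v\}^{1/2}.\]
For $t\le t_1$ we have $a/2\le\lambda^2\le a\le B^2$. For $t\ge t_1$ we have $a\ge B^2/\kappa$ and $2\bar v/\kappa\le\lambda^2\le\bar v$.

Put $\phi:=\frac12\log v$. By Lemma \ref{lem:psi}(a), $|\nabla^j\phi|_{g_H}\lesssim B^{3/2}/\bar v$ for $j\ge1$. Therefore
\begin{equation}\label{eq:phi}
|\nabla\phi|\lesssim\frac{B^{3/2}}{\bar v\sqrt a},\qquad\lambda^j|\nabla^j\phi|\lesssim B^{-1/4}\quad(j\ge1).
\end{equation}
So on the scale $\lambda$, the metric $h$ is $o(1)$-close in every $C^j$ to a product of a hyperbolic plane and a round sphere, with curvatures bounded by $\lambda^{-2}$.

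The Ricci tensor of $h$ is $-g_H-k(\nabla^2\phi+d\phi\otimes d\phi)$ on the base. On the fibre it is $\big(k-1-v(a^{-1}\Delta_{g_H}\phi+k|\nabla\phi|^2)\big)\sigma$. With $X:=-k\nabla\phi$, we obtain
\begin{equation}\label{eq:approx}
\dt h=-2\Ric(h)+\Lie_Xh+E,\qquad E=-2k\,d\phi\otimes d\phi+4|\nabla\phi|^2v\,\sigma .
\end{equation}
In particular,
\begin{equation}\label{eq:E}
|E|\lesssim\frac1{Ba}\quad\text{for }t\le t_1,\qquad|E|\lesssim\frac B{\bar v^2}\quad\text{for }t\ge t_1.
\end{equation}
We compare $h$ with solutions of the Ricci--DeTurck flow with drift $X$,
\begin{equation}\label{eq:DT}
\dt G=-2\Ric(G)+\Lie_{V+X}G,\qquad V^c:=G^{ab}\big({}^G\Gamma^c_{ab}-{}^h\Gamma^c_{ab}\big).
\end{equation}

\begin{definition}
Let $r\le R$ and $s\le t_2$. A \emph{$\delta$-solution} on $D_r\times[0,s]$ is a smooth solution $G$ of \eqref{eq:DT} on $D_r\times S^k\times[0,s]$ such that $G(0)=g_0$ and $Z:=G-h$ satisfies $|Z|\le\delta$.
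\end{definition}

We impose no boundary condition and no symmetry. The constant $\delta>0$ will be small in terms of $n$ only. Let $q$ be the trace-free part of the restriction of $Z$ to $T\H^2$.

\begin{lemma}\label{lem:evol}
Every $\delta$-solution satisfies
\begin{align*}
\dt|Z|^2\le{}&G^{ab}\nabla_a\nabla_b|Z|^2+X(|Z|^2)-(2-c(n)\delta)|\nabla Z|^2+\frac4a|q|^2\\
&+\Big(\frac{2\kappa}{\bar v}+\frac{c(n)\delta}{\lambda^2}\Big)|Z|^2+c(n)|E||Z|.
\end{align*}
\end{lemma}
\begin{proof}
We expand \eqref{eq:DT} as in \cite[Lemma 2.1]{Shi} and subtract \eqref{eq:approx}. With all curvatures taken with respect to $h$, this gives
\begin{align*}
\dt Z_{ij}={}&G^{ab}\nabla_a\nabla_bZ_{ij}+2\Rm_{iajb}Z^{ab}-\Ric_i^aZ_{aj}-\Ric_j^aZ_{ai}\\
&+(\Lie_XZ)_{ij}-E_{ij}+O\big(|\Rm||Z|^2+|\nabla Z|^2\big).
\end{align*}
When we differentiate $|Z|^2$, the Ricci terms cancel against those coming from $\dt h$. The Lie derivatives combine to $X(|Z|^2)$. It remains to estimate $4\Rm_{iajb}Z^{ij}Z^{ab}$. Let $Z'$ and $Z''$ be the restrictions of $Z$ to the base and the fibre. By \eqref{eq:phi}, up to an error $o(1)\lambda^{-2}|Z|^2$, this term is
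\[\frac4a\big(|Z'|^2-(\tr Z')^2\big)+\frac4v\big((\tr Z'')^2-|Z''|^2\big)\le\frac4a|q|^2+\frac{4(k-1)}{\bar v}|Z|^2.\qedhere\]
\end{proof}

On $\H^2$, McKean's constant $\frac14$ is too small to absorb the term containing $q$. We replace it by the bottom of the spectrum on trace-free tensors, which follows from the Weitzenb\"ock formula of N. Koiso \cite{Koiso}.

\begin{lemma}\label{lem:gap}
Every compactly supported, Lipschitz, trace-free symmetric $2$-tensor $q$ on $(\H^2,g_H)$ satisfies $\int|\nabla q|^2\ge2\int|q|^2$.
\end{lemma}\begin{proof}
We may assume that $q$ is smooth. Integrating by parts twice and commuting derivatives gives
\[\int|\nabla q|^2\ge\int\nabla_aq_{bc}\nabla^bq^{ac}=\int|\operatorname{div}q|^2+2\int|q|^2.\qedhere\]
\end{proof}

The following Lyapunov estimate is the main step.

\begin{theorem}\label{thm:L2}
Let $\delta=\delta(n)$ be small enough and let $G$ be a $\delta$-solution on $D_r\times[0,s]$. Then
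\[|Z|\le B^{-2/3}\qquad\text{on }D_{r-L-2}\times S^k\times[0,\min\{s,t_1\}].\]
\end{theorem}
\begin{proof}
Fix a point $(p,\nu,t')$ of this set. Let $r_p:=\dist_{g_H}(p,\cdot)$. Let $\zeta$ be the piecewise linear function which equals $1$ on $[0,L]$ and $0$ on $[L+1,\infty)$. We use the time independent weights
\[\Theta_0:=\exp\Big(-\frac{11}{20}\,r_p-\frac B{100\sqrt{a(t')}}\dist_\sigma(\nu,\cdot)\Big),\qquad\Theta:=\zeta(r_p)\Theta_0,\]
and the measure $\mu:=\vol_{g_H}\times\vol_\sigma$. For $t\le t'$ we have $v\ge B^2/2$ and $a\le a(t')$. Hence
\begin{equation}\label{eq:weight}
a|\nabla\Theta|^2\le0.303\,\Theta^2+C\,\mathbf 1_{\{L\le r_p\le L+1\}}\Theta_0^2.
\end{equation}
Since circles in $\H^2$ have length $2\pi\sinh r_p$,
\begin{equation}\label{eq:mass}
m:=\int\Theta_0^2\,d\mu\le C\Big(\frac{\sqrt{a(t')}}B\Big)^k,\qquad\int_{\{r_p\ge L\}}\Theta_0^2\,d\mu\le Ce^{-L/10}m=CB^{-10}m.
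\end{equation}
Define
\[I(t):=\frac1m\int\Theta^2|Z|^2\,d\mu.\]

We multiply the inequality of Lemma \ref{lem:evol} by $\Theta^2$ and integrate by parts. The derivative of $G^{ab}$ contributes at most $c(n)\delta\Theta^2|\nabla Z|^2$. The drift $X$ and the density $d\mu/d\!\vol_h=a^{-1}e^{-k\phi}$ contribute at most $c(n)|\nabla\phi|\Theta^2|Z||\nabla Z|$, where $|\nabla\phi|\le\delta/\sqrt a$ by \eqref{eq:phi}. Using
\[\Theta^2|\nabla Z|^2+\Theta\langle\nabla\Theta,\nabla|Z|^2\rangle=|\nabla(\Theta Z)|^2-|\nabla\Theta|^2|Z|^2\]
and $|E||Z|\le\delta a^{-1}|Z|^2+\delta^{-1}a|E|^2$, we arrive at
\begin{align*}
mI'\le{}&-(2-c(n)\delta)\int|\nabla(\Theta Z)|^2\,d\mu+\frac4a\int|\Theta q|^2\,d\mu\\
&+(2+c(n)\delta)\int|\nabla\Theta|^2|Z|^2\,d\mu+\Big(\frac{c(n)\delta}a+\frac C{B^2}\Big)mI+Cma\sup|E|^2.
\end{align*}

The slices $\H^2\times\{\nu'\}$ are totally geodesic and have curvature $-1/a$. Applying Lemma \ref{lem:gap} to $\Theta q$ on each slice gives
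\[\int|\nabla(\Theta Z)|^2\,d\mu\ge\frac2a\int|\Theta q|^2\,d\mu.\]
So the first two terms together are at most $c(n)\delta a^{-1}mI$. For small $\delta$, the estimates \eqref{eq:E}, \eqref{eq:weight} and \eqref{eq:mass} now imply
\[I'\le\Big(\frac{0.62}a+\frac C{B^2}\Big)I+\frac{C\Lambda^C}{B^2a}.\]
We have $I(0)\lesssim B^{-2}$ by \eqref{eq:initial}, and $t'\le B^2$. Since $a=1+2t$, integration yields
\[I(t')\lesssim a(t')^{0.31}B^{-2}\le B^{-1.38}.\]

On the $h(t')$-ball of radius $\lambda(t')$ around $(p,\nu)$, the weight $\Theta$ is bounded below. By \eqref{eq:mass}, this ball has $\mu$-measure at least $m/C$. So the mean of $|Z|^2$ over it is $\lesssim B^{-1.38}$. Lemma \ref{lem:interior} gives $|Z|(p,\nu,t')\lesssim B^{-0.69\cdot40/41}$. As $0.69\cdot\frac{40}{41}>\frac23$, the claim follows.
\end{proof}

After the time $t_1$, the base expands only by a bounded factor, and the maximum principle is good enough.

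\begin{theorem}\label{thm:sup}
Let $\delta=\delta(n)$ be small enough and let $G$ be a $\delta$-solution on $D_r\times[0,s]$. Then $|Z|\le B^{-1/10}$ on $D_{r-2L-2}\times S^k\times[0,s]$. Moreover, for each $j$,
\[\lambda^j|\nabla^jZ|=o(1)\qquad\text{on }D_{r-2L-4}\times S^k\times[0,s],\]
uniformly in $r$, $s$ and $G$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:L2} we may assume that $s>t_1$. Put $\mathcal D:=\dt-G^{ab}\nabla_a\nabla_b-X$. We use Lemma \ref{lem:evol}, \eqref{eq:E} and $|E||Z|\le\delta\bar v^{-1}|Z|^2+\delta^{-1}\bar v|E|^2$. For small $\delta$ and $t\ge t_1$, they give
\[\mathcal D|Z|^2\le\Big(\frac{2.1\kappa}{\bar v}+\frac C{B^2}\Big)|Z|^2+\frac{C\Lambda^CB^2}{\bar v^3}.\]
Fix $p\in D_{r-2L-2}$. On $D_L(p)\times S^k\times[t_1,s]$, consider the barrier
\[w:=B^{-4/3}\Big(\frac{B^2}{\bar v}\Big)^{2.2}e^{C_*t/B^2}\cosh r_p .\]
By \eqref{eq:phi},
\[(G^{ab}\nabla_a\nabla_b+X)\cosh r_p\le C\Big(\frac1a+\frac{|\nabla\phi|}{\sqrt a}\Big)\cosh r_p\le\Big(\frac C{B^2}+\frac{o(1)}{\bar v}\Big)\cosh r_p.\]
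Also $w/\bar v\ge B^{8/3}/\bar v^3$. Hence, for a large constant $C_*$, the function $w$ satisfies the reverse of the differential inequality for $|Z|^2$.

At the time $t_1$ we have $|Z|^2\le w$ by Theorem \ref{thm:L2}. On $\{r_p=L\}$ we have $w\ge1\ge|Z|^2$. The maximum principle gives $|Z|^2\le w$. Over the point $p$, this means
\[|Z|^2\le CB^{-4/3}\big(B^{1/2}/\theta\big)^{2.2}\le B^{-1/5}.\]
The derivative estimates follow from Lemma \ref{lem:interior}.
\end{proof}

From now on $\delta=\delta(n)$ is fixed.

\section{Following the Ricci Flow}\label{sec:follow}
The flow on $M$ may develop large curvature elsewhere, so we cannot expect a global DeTurck gauge. We construct one on a shrinking region instead.

\begin{theorem}\label{thm:follow}
Assume that the Ricci flow $g(t)$ starting at $g_0$ is immortal. Then there is an embedding $\Phi:D_{R/2}\times S^k\to M$ such that, for each $j$,
\[\lambda(t_2)^j\big|\nabla^j\big(\Phi^*g(t_2)-h(t_2)\big)\big|=o(1).\]
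\end{theorem}
\begin{proof}
Let $\eta>0$ be a small constant. Put $s_0:=0$, $s_{i+1}:=\min\{s_i+\eta\lambda(s_i)^2,t_2\}$ and $R_i:=R-3Li$. Since $\int_0^{t_2}\lambda^{-2}\,dt\le C\Lambda$, the time $t_2$ is reached after at most $C\Lambda$ steps. Up to that step, $R_i\ge R-C\Lambda^2\ge\frac34R$.

We show by induction that there are embeddings $\Phi_t:D_{R_i}\times S^k\to M$, $t\in[0,s_i]$, such that $\Phi_t^*g(t)$ is a $\delta$-solution on $D_{R_i}\times[0,s_i]$. Theorem \ref{thm:sup}, applied after the last step, then proves the result.

For $i=0$ we take the inclusion. Assume the claim for $i$, and rescale space and time so that $\lambda(s_i)=1$. Then a unit of length in $g_H$ is at least a unit of length in $h$. Consider the Ricci flow
\[\hat g(t):=\Phi_{s_i}^*g(t),\qquad t\ge s_i.\]
On $D_{R_i-2L-4}\times S^k$, the metric $\hat g(s_i)$ is $o(1)$-close to $h(s_i)$ in every $C^j$. This follows from Theorem \ref{thm:sup}, or from \eqref{eq:initial} if $i=0$. By Lemma \ref{lem:pseudo}, the curvature of $\hat g$ and its derivatives are bounded on $D_{R_i-2L-8}\times S^k$ for a definite time. The bounds and the time are independent of $i$ and $B$. For small $\eta$ we therefore have, on this set,
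\begin{equation}\label{eq:step}
|\nabla^j(\hat g(t)-h(t))|\le C_j\eta+o(1)\qquad\text{for }t\in[s_i,s_{i+1}].
\end{equation}

Extend $h$ and $X$ to $\H^2\times S^k$ by cutting off $\psi_\tau$ outside $D_R$. This preserves \eqref{eq:phi}. Extend $\hat g$ by interpolating to $h$ outside $D_{R_i-2L-10}\times S^k$. This preserves \eqref{eq:step}. Now solve the harmonic map heat flow with drift,
\[\dt\Psi=\Delta_{\hat g(t),h(t)}\Psi-X\circ\Psi,\qquad\Psi_{s_i}=\id.\]
Write $\Psi=\exp W$, using the exponential map of $h(s_i)$. Then we have a semilinear, uniformly parabolic system for $W$ with zero initial data. It is posed on a complete manifold of bounded geometry, and its coefficients are uniformly bounded in every $C^j$. By Schauder theory and the contraction mapping principle (compare \cite[Section 2]{CZ}), it has a smooth solution on $[s_i,s_{i+1}]$ with $\|W\|_{C^1}\le C\eta^{1/2}$, provided that $\eta$ is small. In particular, the maps $\Psi_t$ are diffeomorphisms.

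On $D_{R_{i+1}}\times S^k$ we set $\Phi_t:=\Phi_{s_i}\circ\Psi_t^{-1}$. The image of this set under $\Psi_t^{-1}$ lies in the region where nothing was cut off. The metric $G=\Phi_t^*g(t)=(\Psi_t^{-1})^*\hat g(t)$ solves \eqref{eq:DT}, because $\Delta_{G,h}\id=-V$. It continues the previous solution smoothly. Finally, $|G-h|\le C\eta^{1/2}+o(1)\le\delta$ if $\eta$ is small enough. This choice of $\eta$ is independent of $i$ and $B$, and the induction is complete.
\end{proof}

\section{Singularities}\label{sec:sing}
A large region of positive scalar curvature need not cause a singularity, since it may retract like the tip of a long cap. The next lemma uses a winding number to exclude this. It needs no symmetry. The use of solutions of the heat equation as coordinates along a Ricci flow is inspired by \cite{BamEnt}.

\begin{lemma}\label{lem:blowup}
Let $g(t)$, $0\le t\le T\le1$, be a Ricci flow on a closed manifold $M^n$, $n\ge4$, with $\Scal\ge-1$. Let $\xi:M\times[0,T]\to\R^2$ solve $\dt\xi=\Delta_{g(t)}\xi$, with $|\nabla\xi|^2\le\frac1{128n}$ at $t=0$. Let $U\subset M$ be a compact domain and let $\iota:(Q,\partial Q)\to(U,\partial U)$ be continuous. Assume that
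\begin{enumerate}[(a)]
\item at $t=0$ we have $\Scal\ge1/\theta$ on $U\cap\{|\xi|<1\}$;
\item $|\xi|\ge\frac12$ on $\partial U\times[0,T]$;
\item the loop $\xi(\cdot,0)\circ\iota|_{\partial Q}$ has nonzero winding number around $0$.
\end{enumerate}
Then $T<8n\theta$.
\end{lemma}
\begin{proof}
Along Ricci flow, $(\dt-\Delta)|\nabla\xi|^2=-2|\nabla^2\xi|^2$. So the gradient bound persists. Put $S:=\Scal+2\ge1$. From $(\dt-\Delta)\Scal\ge\frac2n\Scal^2$ we get
\[(\dt-\Delta)\frac1S\le-\frac2n\Big(1-\frac2S\Big)^2\le-\frac2n+\frac8{nS}.\]
Hence $u:=e^{-8t/n}/S$ satisfies $0<u\le1$ and
\[(\dt-\Delta)u\le-\frac2ne^{-2}\le-\frac1{4n}.\]
On the other hand, $w:=\theta+8|\xi|^2-\frac t{8n}$ satisfies
\[(\dt-\Delta)w=-16|\nabla\xi|^2-\frac1{8n}\ge-\frac1{4n}.\]
By (a) and (b), $u\le w$ on the parabolic boundary of $U\times[0,T]$. Thus $u\le w$ on all of $U\times[0,T]$.

By (b) and (c), the loop $\xi(\cdot,T)\circ\iota|_{\partial Q}$ still has nonzero winding number. As $Q$ is a disc, $\xi(\cdot,T)$ has a zero in $U$. At this zero, $0<u\le\theta-\frac T{8n}$.
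\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M$ and $g_0$ be as in Proposition \ref{prop:initial}. Then (i) and (ii) hold. Suppose that the Ricci flow $g(t)$ is immortal, and consider the rescaled flow
\[\tilde g(t):=B^{-3/2}g(t_2+B^{3/2}t),\qquad t\ge0.\]
Since $\Scal(g(t))\ge-\frac n{2t}$ and $t_2\ge\frac{B^2}{2\kappa}$, we have $\Scal(\tilde g)\ge-1$. By Theorem \ref{thm:follow}, on $D_{R/2}\times S^k$ the metric $\Phi^*\tilde g(0)$ is $o(1)$-close in every $C^j$ to
\[\tilde a\,g_H+(\theta+2\psi_\tau)\sigma,\qquad\tilde a:=B^{-3/2}a(t_2)\ge B^{1/2}/\kappa,\quad\tau:=\tfrac12\log a(t_2).\]
Here $1\le\tau\le\Lambda+1$. By \eqref{eq:phi}, on balls of any fixed radius this metric is in turn $o(1)$-close to a round cylinder $\R^2\times S^k$.

Let $U:=\Phi(Q\times S^k)$ and $\iota:=\Phi(\cdot,\nu)$ for some $\nu\in S^k$. By Lemma \ref{lem:psi}(c), the cylinders modelling $\tilde g(0)$ near $\partial U$ have squared radius at least $2c_0$. Lemma \ref{lem:pseudo} therefore gives a time $T_*=T_*(n,c_0)\in(0,1]$ up to which $\tilde g$ has bounded geometry on the $\tilde g(0)$-neighbourhood of $\partial U$ of radius $1$, with bounds independent of $B$. The time $T_*$ does not depend on $\theta$, and we choose
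\[\theta:=\frac{T_*}{8n}.\]

Let $(r,\vartheta)$ be polar coordinates around $o$. Let $\chi$ be a smooth function with bounded derivative and $0\le\chi\le1$, such that $\chi(r)=r$ near $0$, $\chi=1$ on $[1,R/4]$ and $\chi=0$ on $[R/3,\infty)$. Let $\xi$ solve the heat equation along $\tilde g$ with initial value $(\chi(r)e^{i\vartheta})\circ\Phi^{-1}$, extended by zero. Then $|\nabla\xi|^2\le C/\tilde a=o(1)$ at $t=0$, and hence at all later times.

We verify the assumptions of Lemma \ref{lem:blowup} with $T=T_*$. At $t=0$, the set $U\cap\{|\xi|<1\}$ lies in $\Phi(D_1\times S^k)$. There Lemma \ref{lem:psi}(b) gives
\[\Scal=\frac{k(k-1)}\theta+o(1)\ge\frac1\theta,\]
which is (a). Near $\partial U$, interior estimates for the heat equation give $|\dt\xi|\le Ct^{-1/2}\sup|\nabla\xi|$. So $\xi$ changes by $o(1)$ on $\partial U\times[0,T_*]$. Since $|\xi|=1$ on $\partial U$ initially, (b) follows. The winding number in (c) is $\pm1$, because $o$ is an interior point of $Q$.

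Lemma \ref{lem:blowup} now gives $T_*<8n\theta=T_*$, a contradiction. Thus for large $B$ the flow becomes singular in finite time.

The metric $g_0$ entered this argument only through \eqref{eq:initial}, and only finitely many orders $j$ were needed. These estimates persist under sufficiently small perturbations of $g_0$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The curvature of the flow in Theorem \ref{thm:main} is unbounded on a finite time interval, while its scalar curvature is bounded below. So its sectional curvatures are not bounded above. For the second statement, lift $g_0$ to the universal cover $\R^n$. By the uniqueness theorem of \cite{CZ}, a complete flow with bounded curvature starting at this lift is the lift of the flow on $M$.
\end{proof}

\begin{appendix}
\section{Interior Estimates and Pseudolocality}\label{app}

\begin{lemma}\label{lem:interior}
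Let $\delta=\delta(n)$ be small enough and let $G$ be a $\delta$-solution on $D_r\times[0,s]$. Then $\lambda^j|\nabla^jZ|\le C_j$ on $D_{r-1}\times S^k\times[0,s]$. If $\mathcal B$ is the $h(t)$-ball of radius $\lambda(t)$ around a point of $D_{r-2}\times S^k$, then at its centre
\[|Z|\le C\Big(\frac1{\vol\mathcal B}\int_{\mathcal B}|Z|^2\Big)^{\frac12\cdot\frac{40}{41}},\qquad\lambda^j|\nabla^jZ|\le C_j\sup_{\mathcal B}|Z|^{1/2}.\]
\end{lemma}
\begin{proof}
Rescale so that $\lambda(t)=1$. By \eqref{eq:phi} and \eqref{eq:approx}, on a backward parabolic neighbourhood of definite size the metric $h$ has bounded geometry, and $\dt h$ and $X$ are bounded in every $C^j$. The first assertion is then the interior estimate for Ricci--DeTurck flow close to its background, see \cite[Section 4]{Shi} and \cite[Theorem 4.3]{Simon02}. The drift and the time dependence of $h$ only add lower order terms with bounded coefficients. Near $t=0$ we use the version with smooth initial data, which applies by \eqref{eq:initial}.

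The other assertions follow from the interpolation inequalities
\[\|Z\|_{C^0}\le C\|Z\|_{L^2}^{\frac{2m}{2m+n}}\|Z\|_{C^m}^{\frac n{2m+n}},\qquad\|Z\|_{C^j}\le C\|Z\|_{C^0}^{1/2}\|Z\|_{C^{2j}}^{1/2}\]
on $\mathcal B$, with $m=20n$.
\end{proof}

\begin{lemma}\label{lem:pseudo}
There is $\varepsilon=\varepsilon(n)>0$ with the following property. Let $g(t)$ be an immortal Ricci flow on a closed $n$-manifold, and let $\omega_n$ be the volume of the Euclidean unit ball. Assume that at $t=0$ the ball of radius $r_0$ around $p$ has $|\Rm|\le r_0^{-2}$ and volume at least $(1-\varepsilon)\omega_nr_0^n$. Then
\[|\Rm|(p,t)\le(\varepsilon r_0)^{-2}\qquad\text{for }0\le t\le(\varepsilon r_0)^2.\]
Suppose that the assumptions hold for all $p$ in an open set, and that the derivatives of the curvature up to order $j$ are bounded there at $t=0$. Then these derivatives remain bounded for $0\le t\le(\varepsilon r_0)^2$ at positive distance from the boundary of the set. The bounds depend only on $n$, $j$, $r_0$, this distance and the initial bounds.
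\end{lemma}
\begin{proof}
The first part is Perelman's pseudolocality theorem \cite[Theorem 10.3]{Per}. The second part is Shi's local derivative estimate in the form \cite[Theorem 3.29]{MT}.
\end{proof}
\end{appendix}

\end{document}
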